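# Finite Time Blow-up for the Repulsive Vlasov–Poisson System in High Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that classical solutions of the Vlasov–Poisson system of plasma physics can break down in finite time. In every dimension $d\ge 2\cdot10^5$ we construct a non-negative, $C^\infty$, compactly supported datum for which the electric field, the spatial density and the velocity support become unbounded in finite time, although the interaction is repulsive. The result holds in the whole space and on the torus, for every Debye length. The solution is a superposition of infinitely many generations of particles, each of which creates the field that accelerates and focuses the next.

## 1 General Overview

### 1.1 Vlasov–Poisson type systems

A collisionless gas of electrons is described by a probability density $f(t,x,v)$ solving

$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla U,\qquad -\varepsilon^2\Delta U=\rho-\rho_b,\qquad \rho=\int f\,dv. \tag{1.1}$$

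Here $\varepsilon$ is the Debye length, and either $x\in\mathbb R^d$ and $\rho_b=0$, or $x\in\mathbb T^d$ and $\rho_b=1$. The force is repulsive and the conserved energy is positive. Reversing the sign gives the gravitational system. Replacing $\rho_b$ by $e^U$ gives the system for ions with thermalized electrons.

In every dimension, a smooth compactly supported datum launches a unique classical solution, which persists as long as the velocity increment along characteristics,

$$Q_*(t)=\sup_{x,v}|V(t;0,x,v)-v|,$$

stays bounded [7]. This quantity controls $\|\rho(t)\|_{L^\infty}$, and through it the Wasserstein stability of solutions [9, 12]. Bounds on $Q_*$ are a main ingredient in the theorem of Griffin-Pickering and Iacobelli [6] on the quasineutral limit for rough data, which is restricted to $d\le3$. We address the question underlying that theory: *is repulsion enough to keep $Q_*$ finite?*

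### 1.2 Previous results on global regularity

Classical solutions are global for $d=2$ (Ukai and Okabe [21]) and for $d=3$ (Pfaffelmoser [17], Schaeffer [18], Lions and Perthame [11], and Batt and Rein [2] on the torus). The ionic model on the torus is treated in [5]. Small data are global in $\mathbb R^3$ [1] and in higher dimension [15]. Outside the class of bounded densities, Huang, Wu and Xiong [8] have recently proved non-uniqueness of weak solutions in $\mathbb R^3$.

The singularities known to arise from smooth data are caused by attraction. Horst [7] proved blow-up for the gravitational system with $d\ge4$ by a virial argument. See also [10], and [3] for attractive Riesz forces. In the repulsive case the virial identity has the opposite sign and expresses dispersion. To our knowledge, no breakdown of a classical solution of (1.1) has been found in any dimension. For the defocusing Schrödinger equation the analogous question was settled in high dimension by Merle, Raphaël, Rodnianski and Szeftel [14], after work of Tao [20] on defocusing wave systems.

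### 1.3 Main Result

**Theorem 1.1.** *Let $d\ge2\cdot10^5$. There exist $0\le f_0\in C_c^\infty(\mathbb R^d\times\mathbb R^d)$ and $T<\infty$ such that the solution of (1.1) with datum $f_0$ is smooth on $[0,T)$ and*

$$\limsup_{t\to T}\|E(t)\|_{L^\infty}=\limsup_{t\to T}\|\rho(t)\|_{L^\infty}=\lim_{t\to T}Q_*(t)=+\infty .$$

The construction is local in space, which gives the following.

**Corollary 1.2.** *Let $d\ge2\cdot10^5$, let $\varepsilon,\eta>0$, and let $\Omega$ be $\mathbb R^d$ or $\mathbb T^d$. Let $g_0\in C^\infty_c(\Omega\times\mathbb R^d)$ be a probability density whose spatial density vanishes on some ball. There is a probability density $f_0\in C_c^\infty$ with*

$$\|f_0-g_0\|_{C^{d-5}}+\|(1+|v|^2)(f_0-g_0)\|_{L^1}\le\eta$$

*whose solution blows up as in Theorem 1.1 at a time $T\le\eta$.*

**Remark 1.3 (Scope of the result).** The bound on $d$ comes from a crude count and is far from what one expects. Heuristically, a self-interacting cloud with velocity spread $Q$ and $f\approx1$ has size $Q^{1-d/2}$ and energy $Q^{4-(d-2)^2/2}$, so concentration becomes cheap for $d\ge5$. We prove nothing for $4\le d<2\cdot10^5$. The proof also does not apply to the ionic model, in which large potentials are screened.

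**Structure of the Proof.** We write $f=\sum_nf_n$ and divide $[0,T)$ into stages. During stage $n$ the particles of generation $f_n$, called *drivers*, move almost on straight lines, and the later generations have negligible density. From one stage to the next, velocities grow by a large factor $\lambda$ and lengths shrink by $\theta/\lambda$, with $\theta$ fixed. There are three ingredients.

(i) *Hollow beams.* Fast particles passing around a small moving ball can create inside it, very accurately, any affine divergence-free gradient field. This remains true if the ball moves much faster than the particles. Such a *carrier* takes a small bunch to $\lambda$ times the speed of its drivers.

(ii) *Reproduction.* All fast motion takes place in eight coordinates. We cut the corresponding phase space of the next generation into cells and assign one carrier to each cell. The number of cells is $\lambda^{C}$, with $C$ independent of $d$. The carriers are kept apart in the other coordinates, where there is room for about $\lambda^{d/6}$ of them. This is where $d$ must be large.

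(iii) *Smoothness.* Until they are needed, the later generations wait in a *reservoir*, which a *lens* refocuses once per stage with bounded distortion. The distortion of $f_n$ at time zero is then $C^n$. Since $\lambda$ tends slowly to infinity, the amplitude of $f_n$ decays faster than any exponential.

The idea of blow-up through a machine that builds a smaller and faster copy of itself is due to Tao [19], who realized it for an averaged Navier–Stokes equation. The two linear systems that we use come from physics: alternating-gradient focusing [4] and the Paul trap [16].

**Outline of the Paper.** Section 2 contains preliminaries, and Section 3 computes the field of a hollow beam. Section 4 defines the generations. Section 5 estimates their characteristics and densities. Section 6 concludes with a fixed point argument and the proof of smoothness.

## 2 Preliminaries

Multiplying $f$ by $\varepsilon^{-2}$, we take $\varepsilon=1$ and drop the normalization of the mass; it is restored in Section 6.3. Until then we work in $\mathbb R^d$. Constants $c,C>0$ depend only on $d$ unless stated otherwise. We write $\mathrm{Sym}_0(j)$ for the symmetric trace-free $j\times j$ matrices.

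### 2.1 The Coulomb kernel

Let $K_j(x)=x/(|\mathbb S^{j-1}||x|^j)$, so that $E=K_d*\rho$. We split $x=(x_\parallel,x_\perp)\in\mathbb R^8\times\mathbb R^{d-8}$, and similarly $v$. Direct integration gives three facts.

- **(K1)** $\int K_d\,dx_\perp=(K_8(x_\parallel),0)$ and $\int|K_d|\,dx_\perp\le C|x_\parallel|^{-7}$.
- **(K2)** If $\sup_{x_\perp}\int|\rho|\,dx_\parallel\le\mathfrak m$, the part of $\rho$ at transverse distance at least $a$ from a point creates there a field of size at most $C\mathfrak ma^{-7}$.
- **(K3)** If $\rho$ is supported in $\{|x_\perp|\le4\}$, then $\|K_d*\rho\|_\infty\le C\|\rho\|_\infty$.

A bounded compactly supported density has a log-Lipschitz field, and hence a unique measure-preserving characteristic flow. If the support lies in a ball of radius $R\ge1$, we have the standard estimate

$$\|\nabla K_d*\rho\|_\infty\le C\|\rho\|_\infty\big(1+\log(R/\delta)\big)+C\alpha^{-1}\delta^\alpha[\rho]_{C^\alpha},\qquad 0<\alpha,\delta\le1. \tag{2.1}$$

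### 2.2 Two linear systems

**Lemma 2.1 (Focusing).** *There is a diagonal $A_0\in C_c^\infty((1,2);\mathrm{Sym}_0(d))$ such that the solution of $\ddot Y=A_0Y$, $Y(5)=0$, $\dot Y(5)=I$ satisfies $\dot Y(0)=0$ and $|Y(t)^{-1}|\le C/(5-t)$ on $[0,5)$.*

*Proof.* Fix a diagonal $Q$ with $\operatorname{tr}Q=0$ and $\operatorname{tr}Q^2=d$, and a non-zero $\phi\in C_c^\infty(1,2)$. Let $\ddot b=-\dot\phi^2b$ with $b(0)=1$, $\dot b(0)=0$. The first zero of $b$ depends continuously on the amplitude of $\phi$. It tends to infinity for small amplitude, and by Sturm comparison it is less than $2$ for large amplitude. Choose the amplitude so that it equals $5$. Then $Y=be^{\phi Q}/\dot b(5)$ has the required properties, with

$$A_0=(\ddot\phi+2\dot\phi\,\dot b/b)\,Q+\dot\phi^2(Q^2-I).\qquad\square$$

Fix $C_0\ge1$ such that $|Y|+|\dot Y|\le C_0$ on $[0,5]$, and such that $|\ddot X-A_0X|\le\delta$ on $[t,5]$ implies

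$$|X(t)-Y(t)\dot X(5)|+|\dot X(t)-\dot Y(t)\dot X(5)|\le C_0(|X(5)|+\delta). \tag{2.2}$$

For large $\omega$, let $\iota$ be a cutoff supported in $[3,4]$, equal to $1$ on $[3+\frac1\omega,4-\frac1\omega]$, with $|\iota^{(k)}|\le C_k\omega^k$. Set

$$A_*(t)=\tfrac1{10}\,\omega^2\iota(t)\cos(\omega t)\operatorname{diag}(I_4,-I_4),\qquad I_\omega=[3-\tfrac1\omega,4+\tfrac1\omega].$$

**Lemma 2.2 (Trapping).** *If $|\ddot y-A_*y|\le\delta$ on $[t,t']\subset I_\omega$, then*

$$\omega|y(t)|+|\dot y(t)|\le C\big(\omega|y(t')|+|\dot y(t')|+\delta\big).$$

*Proof.* The Mathieu equations $y''=\pm\frac1{10}\cos(\tau)\,y$ lie in the interior of the first stability zone [13, 16], so their propagators are uniformly bounded. In the variable $\tau=\omega t$, the part of $I_\omega$ where $\iota\ne1$ has length at most $4$. Conclude by Duhamel's formula. $\square$

### 2.3 Parameters and frames

Put $\kappa=1/(4C_0)$, $\theta=(\kappa/100)^2$ and

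$$\lambda_n=\lambda_0+\log(1+n),\qquad \ell_n=\lambda_n^{-1000},\qquad W_n=\ell_n^{-1},\qquad \omega_n=\lambda_n^{60},\qquad a_n=\lambda_n^{-1/3}.$$

The number $\lambda_0$ is taken large in terms of $d$. In particular, the fixed powers of $\lambda_{n+1}/\lambda_n$ that occur below are at most $1.1$. We omit the index $n$ when it is clear.

Let $H,H'\subset\mathbb R^{d-8}$ be orthogonal subspaces of dimension $\lfloor(d-8)/2\rfloor$. Let $J$ be a linear isometry of $\mathbb R^d$ that preserves the splitting, exchanges $e_1$ and $e_2$, and exchanges $H$ and $H'$. Given $L_0,\tau_0>0$, define

$$L_{n+1}=\frac{\theta L_n}{\lambda_n},\qquad \tau_{n+1}=\frac{\theta\tau_n}{\lambda_n^2},\qquad t_0=0,\qquad t_{n+1}=t_n+5\tau_n,\qquad T=\lim t_n.$$

The point with coordinates $(t,x,v)$ in *frame $n$* is the physical point $(t_n+\tau_nt,\;L_nJ^nx,\;L_n\tau_n^{-1}J^nv)$. Densities in frame $n$ are measured in units of $\tau_n^{-2}$, so that (1.1) has the same form in every frame. Passing from frame $n+1$ to frame $n$ applies $J$ and multiplies quantities as follows.

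| $x$ | $v$ | $\rho$ | $E$ | $f$ | mass |
|---|---|---|---|---|---|
| $\theta/\lambda$ | $\lambda$ | $\lambda^4/\theta^2$ | $\lambda^3/\theta$ | $\lambda^{4-d}/\theta^2$ | $\lambda^{4-d}\theta^{d-2}$ |

In frame $n$, *stage $n$* is the interval $[0,5]$, and the time $T$ lies in $(5,6)$.

## 3 Estimates for the Electric Field

Let $\mathcal V=\bar B(We_1,W/10)\subset\mathbb R^8$. We arrange straight lines with velocities in $\mathcal V$ so that they create a prescribed field near a moving point $\xi(t)$.

**Proposition 3.1.** *Let $(j,r)$ be $(d,1)$ or $(8,\ell)$, and let $I$ be an interval of length one. Let $\xi:\mathbb R\to\mathbb R^8\subset\mathbb R^j$, $A:\mathbb R\to\mathrm{Sym}_0(j)$ and $\mu:\mathbb R\to\mathbb R$ be smooth, with $\mu$ supported in $I$. Assume that:*

*(a) $|\dot\xi|+|\ddot\xi|\le C\lambda W$, and the convex hull of $\dot\xi(\mathbb R)$ is at distance at least $W/2$ from $\mathcal V$;*

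*(b) $|\ddot\xi|+r|A|\le\mu$ and $\mu+|\dot\mu|+|\dddot\xi|+r|\dot A|\le C\lambda/r$.*

*Then there is a smooth function $\gamma(s,y,v)$ on $\mathbb R\times\mathbb R^j\times\mathbb R^8$, supported in $I\times\{|y|\le3r\}\times\mathcal V$, with*

$$0\le\gamma\le C\lambda^{10}W^{-7}r^{-3}, \tag{3.1}$$

*such that the lines $\Lambda(t)=\xi(s)+y+(t-s)v$, $(s,y,v)\in\operatorname{supp}\gamma$, satisfy, for all $t$ and all $|z|\le3r/4$,*

$$|\xi(t)+z-\Lambda(t)|\ge c\,(r+W|t-s|), \tag{3.2}$$

$$\Big|\int K_j\big(\xi(t)+z-\Lambda(t)\big)\,\gamma\,ds\,dy\,dv-\ddot\xi(t)-A(t)z\Big|\le C\lambda^{20}\ell. \tag{3.3}$$

*Proof.* **Step 1: one direction.** For $w\in\mathbb R^8\setminus\{0\}$, let $\Pi_w$ be the orthogonal projection of $\mathbb R^j$ onto $w^\perp$. Let $P_w$ be the orthogonal projection of $\mathbb F=\mathbb R^j\times\mathrm{Sym}_0(j)$ onto the pairs $(b,B)$ with $b\cdot w=0$ and $Bw=0$. Explicitly,

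$$P_w(b,B)=\Big(\Pi_wb,\ \Pi_wB\Pi_w+\frac{w\cdot Bw}{(j-1)|w|^2}\,\Pi_w\Big).$$

Fix a non-zero $0\le\sigma\in C_c^\infty(1,2)$, and let $(b,B)$ be in the range of $P_w$. In the $(j-1)$-dimensional space $w^\perp$, consider the densities

$$\sigma(|z|),\qquad \sigma(|z|)\,b\cdot z,\qquad \sigma(|z|)\,z\cdot Bz.$$

By the expansion of the Newtonian potential in spherical harmonics, their fields in the unit ball are $0$, $c_1b$ and $c_2Bz$, with constants $c_1,c_2\ne0$. Hence, for any constant $h_0$, if

$$h(z)=\sigma(|z|)\big(h_0+c_1^{-1}b\cdot z+c_2^{-1}z\cdot Bz\big),$$

the hollow cylinder $r^{-1}h(\Pi_wy/r)$ in $\mathbb R^j$ creates exactly the field $b+Bz/r$ at points $|z|<r$.

**Step 2: superposition.** Fix a probability density $\chi\in C_c^\infty(B(e_1,1/10))$ on $\mathbb R^8$, and set

$$G(s)=\int P_{v-\dot\xi(s)/W}\,\chi(v)\,dv .$$

For $\mathbf a\in\mathbb F$, the map $p(w)=|w|^4P_w\mathbf a$ is a homogeneous polynomial of degree four. It vanishes identically only if $\mathbf a=0$. Indeed, if $P_{e_i}(b,B)=0$ for $i=1,2,3$, then $b=0$ and the compression of $B$ to each $e_i^\perp$ is scalar. So $B$ is scalar, hence zero.

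By equivalence of norms on polynomials of degree at most four,

$$\int|p(v-\zeta)|^2\chi(v)\,dv\ge c|\nabla^4p|^2\ge c|\mathbf a|^2\qquad\text{for every }\zeta\in\mathbb R^8 .$$

With (a), this gives $G\ge c\lambda^{-8}$. Also $|\dot G|\le C\lambda$. Thus $\mathbf a(s)=G(s)^{-1}(\ddot\xi,rA)$ satisfies $|\mathbf a|\le C\lambda^8\mu$ and $|\dot{\mathbf a}|\le C\lambda^{18}/r$.

For $w=v-\dot\xi(s)$, define $h$ as in Step 1 with $(b,B)=P_w\mathbf a(s)$ and $h_0=C\lambda^8\mu(s)$, where $C$ is large enough that $h\ge0$. Fix a probability density $\beta\in C_c^\infty(-1,1)$ and put

$$\gamma(s,y,v)=W^{-8}\chi\Big(\frac vW\Big)\,\frac{|w|}{r^2}\,\beta\Big(\frac{y\cdot w}{r|w|}\Big)\,h\Big(\frac{\Pi_wy}{r}\Big).$$

Then (3.1) holds, and

$$\int(\gamma+|\partial_s\gamma|)\,dy\,dv\le C\lambda^{19}Wr^{j-3}. \tag{3.4}$$

Integrating $\gamma$ along the direction $w$ produces the cylinder of Step 1. Since $G\mathbf a=(\ddot\xi,rA)$, we obtain the identity

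$$\int K_j\big(z-y-(t-s)(v-\dot\xi(t))\big)\,\gamma(t,y,v)\,ds\,dy\,dv=\ddot\xi(t)+A(t)z. \tag{3.5}$$

**Step 3: the error.** Put $u=|t-s|$. Let $s'$ lie between $s$ and $t$, let $(s',y,v)\in\operatorname{supp}\gamma$, and let $\zeta$ be any convex combination of values of $\dot\xi$ between $s$ and $t$. We claim that

$$|z-y-(t-s)(v-\zeta)|\ge c(r+Wu).$$

If $Wu\ge10r$, this follows from $|v-\zeta|\ge W/2$. Otherwise apply $\Pi_w$ with $w=v-\dot\xi(s')$. Since $|\Pi_wy|\ge r$ and $|\zeta-\dot\xi(s')|\le C\lambda Wu$, the left side is at least $r/4-C\lambda Wu^2\ge r/5$. This proves the claim, and (3.2) is a special case.

To pass from (3.5) to the integral in (3.3), we replace $\gamma(t,\cdot)$ by $\gamma(s,\cdot)$, and $\dot\xi(t)$ by $(\xi(t)-\xi(s))/(t-s)$. By (3.4) and the claim, the error is at most

$$C\lambda^{19}Wr^{j-3}\int_0^\infty\Big(\frac{u}{(r+Wu)^{j-1}}+\frac{\lambda Wu^2}{(r+Wu)^{j}}\Big)du\le\frac{C\lambda^{20}}{W}.\qquad\square$$

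## 4 Construction of the Generations

All objects in this section are explicit. In frame $n$ we define the reservoir, and two regions of position space:

$$\mathcal R_n=\{|x|\le\tfrac12,\ |v|\le\sqrt\theta/\lambda\},$$

$$\mathcal Z_n=\{|x_\parallel|\le10\lambda W,\ |x_\perp|\le4\},\qquad \mathcal O_n=\{|x_\parallel|\le W,\ |x_\perp|\le\kappa/4\}.$$

Read in frame $n$, the next region satisfies

$$\mathcal Z_{n+1}\subset\{|x_\parallel|\le W/100,\ |x_\perp|\le4\theta/\lambda\}\subset\mathcal O_n\subset\mathcal Z_n. \tag{4.1}$$

### 4.1 Cells and carriers

At time $5$ in frame $n$, the coordinates $(x_\parallel,v_\parallel)$ of generation $n+1$ will lie in

$$\mathcal K=\bar B(0,W/100)\times\bar B(\lambda W_{n+1}e_2,\ \lambda W_{n+1}/10).$$

Choose points $(x_q,v_q)\in\mathcal K$, $1\le q\le N$, and smooth $\varphi_q\ge0$ supported in the balls of radius $\ell/\lambda$ about them. We require that these balls have bounded overlap, that $\sum\varphi_q\le1$ with equality on $\mathcal K$, and that $|\nabla^k\varphi_q|\le C_k(\lambda/\ell)^k$. We call the balls *cells*. Their number satisfies

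$$N\le C(\lambda^2W/\ell)^{16}=C\lambda^{32032}.$$

The sphere of radius $\kappa$ in $H$ contains $ca^{1-\dim H}$ points at mutual distances at least $100a$. Since $d\ge2\cdot10^5$, this number is at least $c\lambda^{33000}>N$. We can therefore assign a different such point $u_q$ to each cell. As these points have equal length,

$$|su_q-s'u_{q'}|\ge\tfrac{s'}2|u_q-u_{q'}|\ge25a\qquad(q\ne q',\ s\ge0,\ s'\ge\tfrac12). \tag{4.2}$$

Let $S_q(k)\subset\mathbb R^{d-8}$ be the $ka$-neighbourhood of the segment $\{-su_q:\frac12\le s\le\frac52\}$. By (4.2) the sets $S_q(6)$ are disjoint, and so are their projections onto $H$. Let $\zeta_q$ be a cutoff at scale $a$, equal to $1$ on $S_q(3)$ and supported in $S_q(4)$.

Fix a smooth step $\vartheta$ that rises from $0$ to $1$ on $[\frac{13}4,\frac{15}4]$, with $|\dot\vartheta|\le10$. Stage $n$ uses the following *devices*.

- The *lens* ($q=0$): $j=d$, $r_0=1$, $I_0=[1,2]$, $\xi_0=0$ and $A=A_0$. We set $S_0(k)=\mathbb R^{d-8}$.
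- The *carriers* ($1\le q\le N$): $j=8$, $r_q=\ell$, $I_q=[3,4]$, $A=A_*$ and
$$\xi_q(t)=\vartheta(t)\big(x_q+(t-5)v_q\big).$$

The hypotheses of Proposition 3.1 are clear for the lens. For a carrier, $\dot\xi_q$ takes values in the convex set $\mathbb Rv_q+\bar B(0,W/10)$, which is at distance at least $W/2$ from $\mathcal V$. This gives (a). For (b), take for $\mu$ the sum of $C\ell\omega^2\iota$ and of $C\lambda W$ times a fixed bump function, and note that $\ell\omega^3\le1$.

Let $\gamma_q$ be the functions given by Proposition 3.1. We will often use the following consequence of (a), valid for all $q\ge0$:

$$|(t-s)v-\xi_q(t)+\xi_q(s)|\ge\tfrac12W|t-s|\qquad(v\in\mathcal V). \tag{4.3}$$

### 4.2 The generations

Let $\psi$ be a smooth probability density supported in the unit ball of $\mathbb R^{d-8}$. We attach a transverse velocity to each cell by setting, in the coordinates of frame $n$,

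$$\Xi_{n+1}=\lambda^{2(d-8)}\sum_{q\ge1}\varphi_q(x_\parallel,v_\parallel)\,\psi\big(\lambda(v_\perp-u_q)\big).$$

We regard $\Xi_{n+1}$ as a scalar function, and write it as $\Xi_{n+1}(x_\parallel,v)$ in the coordinates of frame $n+1$. We also set $\Xi_0=\lambda_0^{2(d-8)}\psi(\lambda_0^2v_\perp)$. Then, in frame $n$, we have $\int\Xi_n\,dv_\perp\le1$, with equality over the set $\mathcal K$ of the previous stage. On the support of $\Xi_n$,

$$|v_\perp|\le\lambda^{-1},\qquad |\mathrm{proj}_Hv_\perp|\le2\lambda^{-2}. \tag{4.4}$$

The second bound holds because $J$ maps the previous points $u_q$ into $H'$.

Put $\Gamma_0=\gamma_0(s,x,v_\parallel)$, and $\Gamma_q=\gamma_q(s,x_\parallel-\xi_q(s),v_\parallel)\,\zeta_q(x_\perp)$ for $q\ge1$. In frame $n$ define

$$\bar f_n(t,x,v)=\Xi_n(x_\parallel-tv_\parallel,v)\sum_{q\ge0}\int\Gamma_q\big(s,x-(t-s)v,v_\parallel\big)\,ds. \tag{4.5}$$

This is a smooth, non-negative, compactly supported solution of the free transport equation. It is a superposition of straight trajectories $(\bar X,\bar V)$, each labelled by a device $q$ and a time $s\in I_q$.

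For $0\le t\le6$ these trajectories satisfy $|\bar X_\parallel|\le9\lambda W$ and $|\bar X_\perp|\le\frac72$. By (4.1), they therefore start where $\int\Xi_n\,dv_\perp=1$.

Each line meets at most one carrier. By (4.3), it stays in the support of $\Gamma_q$ for a time at most $Cr_q/W$. Hence (3.1) gives

$$\bar f_n\le C\lambda^{2d-6}\ell^6,\qquad \int\bar f_n\,dx\,dv\le\lambda^{11}W. \tag{4.6}$$

Moreover, each $C^k$ norm of $\bar f_n(0)$ is at most $C_k\lambda^{C_k}$.

## 5 Estimates on Characteristics and Densities

In frame $n$, let

$$D_q(t,x)=r_q+|x_\parallel-\xi_q(t)|+W\operatorname{dist}(t,I_q).$$

**Definition 5.1.** A measurable function $\rho\ge0$ supported in $[0,T)\times\mathcal Z_0$ is *admissible* if, in every frame $n$ and for almost every time, $\rho$ and $E=K_d*\rho$ satisfy the following conditions.

**(A1)** For $0\le t\le5$, we have $\rho\le\ell^{-3}$.

**(A2)** For $t\ge0$, except when $t>5$ and $x\in\mathcal O_n$,
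$$|E|\le\ell^3+\lambda^{20}\sum_{q\ge0}r_q^5D_q^{-6}\,\mathbf 1_{S_q(6)}(x_\perp).$$

**(A3)** For $0\le t\le\frac52$ and $|x|\le\frac34$,
$$|E-A_0(t)x|\le\lambda^{40}\ell.$$
For $q\ge1$, $\frac52\le t\le5$, $|x_\parallel-\xi_q(t)|\le\frac34\ell$ and $x_\perp\in S_q(1)$,
$$\big|E-\big(\ddot\xi_q+A_*(x_\parallel-\xi_q),\,0\big)\big|\le\lambda^{40}\ell .$$

We call the spatial regions in (A3) the *cores* of the devices.

Fix an admissible $\rho$. Let $f_n$ be the function transported by the flow of $E$ on $[0,T)$ that equals $\bar f_n(0)$ at time $0$ of frame $n$. Write $\rho_n$ for its density, $E_n=K_d*\rho_n$ for its field, and $\rho_{n,q}$ for the part of $\rho_n$ belonging to device $q$. Our aim is to show that $\sum_n\rho_n$ is admissible.

### 5.1 Forward in time

Let $(X,V)$ be the characteristic with the same data at $t=0$ as a line $(\bar X,\bar V)$ with label $(q,s)$. We call it a *driver* of device $q$.

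**Lemma 5.2.** *In frame $n$, the following hold for $t\ge0$.*

*(i) We have $|V-\bar V|\le C\lambda^{20}\ell$ and $|X-\bar X|\le C\lambda^{20}\ell^2(r_q+W|t-s|)$. In particular $X\in\mathcal Z_n$ and $X_\perp\in S_q(5)$, and $X\notin\mathcal O_n$ when $t\ge5$.*

*(ii) We have $\rho_{n,q}\le\lambda^{530}r_q^5D_q^{-7}$.*

*(iii) We have $|E_n|\le\lambda^{535}\ell^4+C\lambda^{17}\sum_qr_q^5D_q^{-6}\mathbf 1_{S_q(6)}$.*

*(iv) The field $E_n$ satisfies (A3) with $\lambda^{38}\ell$ in place of $\lambda^{40}\ell$.*

*Proof.* Write $r=r_q$ and $u=|t-s|$.

*(i)* We argue by continuity, assuming that $|X-\bar X|\le\ell^{3/2}(r+Wu)$. This bound is at most $7\ell^{1/2}$, so (4.4) gives $X\in\mathcal Z_n$ and $X_\perp\in S_q(5)$. For $t\ge5$, a driver of the lens has $|X_\parallel|>2W$, and a driver of a carrier has $|X_\perp|>\kappa/3$. Hence (A2) applies along $X$. By (4.3) and (a),

$$c(r+Wu)\le D_q(t,X)\le C\lambda(r+Wu), \tag{5.1}$$

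and the same holds for $\bar X$.

At most one other term of the sum in (A2) is present, and it has $D\ge cW$. To see this, recall that every $\xi_{q'}$ vanishes up to time $3$.

- A driver of a carrier has $D_0\ge cW$. This follows from (4.3) if $t\le\frac52$, and from the distance in time if $t\ge\frac52$.
- A driver of the lens has $D_{q'}\ge cW$ for $q'\ge1$. This follows from the distance in time if $t\le\frac52$, and from (4.3) if $t\ge\frac52$.

Therefore $|\ddot X|\le2\ell^3+C\lambda^{20}r^5(r+Wu)^{-6}$. Integrating once and twice from $t=0$ gives (i) and closes the continuity argument.

*(ii)* Consider first the density $\bar\rho_{n,q}$ of the free solution. For fixed $(t,x,s)$, the velocity $v_\parallel\in\mathcal V$ lies in a ball of radius $3r/u$, hence in a set of measure at most $CW^8(1+Wu/r)^{-8}$. By (5.1), only times $s$ with $r+Wu\ge cD_q/\lambda$ contribute. Integrating in $v_\perp$, then $v_\parallel$, then $s$, and using (3.1), we find

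$$\bar\rho_{n,q}\le C\lambda^{17}r^5D_q^{-7}. \tag{5.2}$$

For the true density there are two losses.

First, by (i) the radius of the ball becomes $C\lambda^{20}r/u$. This costs a factor $C\lambda^{160}$.

Second, $\Xi_n$ is now evaluated at the initial point of the characteristic through $(t,x,v)$. The parallel coordinates of this point are within $C\lambda^{20}\ell$ of $(x_\parallel-tv_\parallel,v_\parallel)$. So, as $v_\perp$ varies, at most $C(\lambda^{22})^{16}$ cells of the previous stage contribute. Each contributes at most $C$ to the integral in $v_\perp$, because $\lambda^{20}\ell\ll\lambda^{-2}$. This costs a factor $C\lambda^{352}$, and (ii) follows.

*(iii)* By (5.2) and (K1),

$$\int|K_d(x-y)|\,\bar\rho_{n,q}(t,y)\,dy\le C\lambda^{17}r^5D_q(t,x)^{-6}. \tag{5.3}$$

We claim the same bound for $\rho_{n,q}$. By (ii), the ball of radius $\ell D_q(t,x)$ about $x$ contributes at most $C\lambda^{530}\ell\,r^5D_q^{-6}$. For a driver outside this ball, (i) and (5.1) give

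$$|X-\bar X|\le C\lambda^{20}\ell^2\big(D_q(t,x)+|x-X|\big)\le|x-X|.$$

Hence $|K_d(x-X)|\le C|K_d(x-\bar X)|$, and the claim follows from (5.3).

We apply the claim to the devices with $x_\perp\in S_q(6)$. The densities of the remaining carriers have disjoint transverse supports, at distance at least $a$ from $x_\perp$. By (ii), each satisfies

$$\int\rho_{n,q}\,dx_\parallel\le C\lambda^{530}\ell^5\cdot\lambda W.$$

By (K2), their total field is at most $\lambda^{535}\ell^4$.

*(iv)* Let $(t,x)$ be as in (A3) for device $q$. By the proof of (iii), the other devices contribute at most $2\lambda^{535}\ell^4$. By (3.2), (4.4) and (i), the drivers of device $q$ satisfy

$$|x-X|,\ |x-\bar X|\ge c(r+Wu). \tag{5.4}$$

By (i) and (5.3), replacing $X$ by $\bar X$ therefore changes their field by at most

$$C\lambda^{20}\ell^2\cdot\lambda^{17}/r\le C\lambda^{37}\ell.$$

For the lens, $\bar X$ differs from the line $\Lambda$ of Proposition 3.1 by $u|v_\perp|\le\ell(1+Wu)$. Removing this drift costs $C\lambda^{17}\ell$. Then $\Xi_n$ integrates to one, and (3.3) applies.

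For a carrier, let $\varrho(t,x_\parallel)$ be the density of the lines of Proposition 3.1 in $\mathbb R^8$. By (4.4) and (4.5), we have $0\le\bar\rho_{n,q}\le\varrho$, with equality when $x_\perp\in S_q(2)$. By (K2), replacing $\bar\rho_{n,q}$ by $\varrho$ costs less than $\ell^3$. We conclude by (K1) and (3.3). $\square$

### 5.2 Backward in time

In frame $n$, for $q\ge1$, let

$$\mathcal B_q=\Big\{|(x_\parallel,v_\parallel)-(x_q,v_q)|\le\frac{2\ell}\lambda,\quad|x_\perp|\le\frac{8\theta}\lambda,\quad|v_\perp-u_q|\le\frac2\lambda\Big\}.$$

The terms of $\Xi_{n+1}$ decompose $f_{n+1}$ into *bunches*. At $t=5$, the $q$-th bunch is supported in the concentric copy of $\mathcal B_q$ of half the size.

**Lemma 5.3.** *Let $(X,V)$ be a characteristic during stage $n$.*

*(i) If it is in $\mathcal R_{n+1}$ at $t=5$, then it is in $\mathcal R_n$ at $t=0$. It satisfies $|X|\le\frac12$ and $|V|\le1$ throughout, and $|X|\le\kappa/8$ for $t\ge\frac52$.*

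*(ii) If it is in $\mathcal B_q$ at $t=5$, then it is in $\mathcal R_n$ at $t=0$. Throughout the stage, $X\in\mathcal Z_n$ and*

$$|X_\parallel-\xi_q|+|V_\parallel-\dot\xi_q|\le C\omega\ell,\qquad |X_\perp-Yu_q|+|V_\perp-\dot Yu_q|\le C/\lambda. \tag{5.5}$$

*(iii) The distance from $X(t)$ to the support of $\sum_{m\le n}\rho_m(t)$ is at least $c$ in case (i), and at least $\ell/4$ in case (ii).*

*Proof.* Each estimate is closed by a continuity argument, backward in time.

*(i)* At $t=5$ we have $|X|\le\theta/\lambda$ and $|V|\le\sqrt\theta$. For $t\ge\frac52$ and $|x|\le\kappa/4$, condition (A2) gives $|E|\le2\ell^3$. For $t\le\frac52$ we use (A3). So (2.2) holds with $\delta=\lambda^{40}\ell$. Since $\dot Y(0)=0$,

$$|V(0)|\le C_0(\theta/\lambda+\delta)\le\sqrt\theta/\lambda.$$

The other bounds also follow from (2.2), using $Y(t)=(t-5)I$ for $t\ge2$.

*(ii)* Let $y=X_\parallel-\xi_q$. For $t\in[\frac52,5]\setminus I_\omega$, every $D_{q'}$ is at least $W/\omega$, so $|E|\le2\ell^3$ everywhere. Thus $|y|+|\dot y|\le C\ell/\lambda$ at the right endpoint of $I_\omega$.

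On $I_\omega$, as long as $X$ is in the core, (A3) and Lemma 2.2 give

$$\omega|y|+|\dot y|\le C(\omega\ell/\lambda+\lambda^{40}\ell).$$

Hence $|y|\le C\ell/\lambda$. Also $X_\perp=(t-5)u_q+O(1/\lambda)$ lies in $S_q(1)$. So $X$ remains in the core throughout $I_\omega$.

At $t=\frac52$, the characteristic is therefore within $C\omega\ell$ of the free trajectory with zero parallel components and the same transverse data at $t=5$. On $[0,\frac52]$, we apply (A3) and (2.2). This gives (5.5), together with

$$|X|\le C_0\kappa+C/\lambda\le\tfrac12,\qquad |V(0)|\le8C_0\theta/\lambda+C\omega\ell\le\sqrt\theta/\lambda .$$

*(iii)* A generation $m<n$ lies outside $\mathcal O_m$, while $X\in\mathcal Z_{m+1}$. By (4.1) it is far from $X$. It remains to consider the drivers of generation $n$.

For $t\le\frac52$ we have $|X|\le\frac12$. The drivers of the lens avoid its core, by (5.4). The drivers of the carriers have $|x_\parallel|\ge cW$, by (4.3).

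For $t\ge\frac52$, the drivers of the lens are at distance at least $cW$ from every $\xi_{q'}(t)$. In case (i), the drivers of the carriers have $|x_\perp|>\kappa/3$, which suffices. In case (ii), the drivers of the carriers $q'\ne q$ are separated from $X$ by (4.2). The drivers of carrier $q$ avoid its core when $t\in I_\omega$, and at other times they are at distance at least $cW/\omega$ from $\xi_q(t)$. $\square$

By iteration, generation $m$ lies in $\mathcal R_n$ at time $t_n$ whenever $n<m$. Together with Lemma 5.2(i), this shows that

$$\operatorname{supp}\rho_m(t)\subset\mathcal Z_n\qquad\text{for all }m\ge n\text{ and all physical times }t\ge t_n. \tag{5.6}$$

**Lemma 5.4.** *During stage $n$, in frame $n$, we have $\|\rho_m\|_\infty\le2^{n-m}\ell^5$ for all $m>n$.*

*Proof.* By (4.6) and the table of Section 2.3, in frame $n$,

$$f_{n+1}\le C\lambda^{d-2}\ell^6,\qquad f_m\le C2^{n-m}\lambda^2\ell^6\quad(m\ge n+2).$$

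For $m\ge n+2$ the velocities are bounded by $1$, and the claim follows.

Let $m=n+1$ and $t\le5-\lambda^{-1/2}$. By (5.5), the velocities of one bunch lie in a set of measure at most $C\lambda^{8-d}$. Its density is therefore at most $C\lambda^6\ell^6$. Different bunches are spatially disjoint, because Lemma 2.1 gives

$$|Y(t)(u_q-u_{q'})|\ge c\lambda^{-1/2}a\gg\lambda^{-1}.$$

For $5-\lambda^{-1/2}\le t\le5$ we pass to frame $n+1$, where these times lie in $[-C\lambda^{3/2},0]$. Since $|E|\le2\ell^3$ in frame $n$, the characteristics deviate from straight lines by $O(\ell^3)$.

We repeat the count of Lemma 5.2(ii) for each device $q$ of stage $n+1$. Now $|t-s|\ge1$, so $v_\parallel$ lies in a ball of radius $Cr_q$. For each $v_\parallel$, only boundedly many cells contribute. By (3.1),

$$\rho_{n+1,q}\le C\lambda^{10}\ell^7r_q^5.$$

By (4.4), the projection of a trajectory onto $H$ moves by at most $C\lambda^{-1/2}\ll a$. So the densities of different carriers still have disjoint supports. Returning to frame $n$ gives $\rho_{n+1}\le C\lambda^{14}\ell^7$. $\square$

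### 5.3 Closing the estimates

**Proposition 5.5.** *Admissible densities exist. If $\rho$ is admissible, then so is $\sum_m\rho_m$.*

*Proof.* We start with the second statement. The support condition follows from (5.6). Fix a frame $n$ and a time $t\ge0$.

*Earlier generations.* Let $m<n$. In frame $m$ the time is at least $5$, so every $D_q$ is at least $W_m$. In that frame, Lemma 5.2 gives $\rho_m\le1$ and $|E_m|\le2\lambda_m^{535}\ell_m^4$. Each passage to the next frame gains at least a factor $\lambda^{-3}$. Thus in frame $n$ these generations have total density at most $1$ and total field at most $\lambda^{535}\ell^4$.

*Later generations.* For $t\le5$, their total density is at most $\ell^5$ by Lemma 5.4, and their field is at most $C\ell^5$ by (K3). For $t>5$, by (5.6) and (4.1), they lie at distance at least $c$ from the complement of $\mathcal O_n$. By (4.6) their total mass is at most $C\lambda^{15-d}W\le\ell^5$. So their field outside $\mathcal O_n$ is again at most $C\ell^5$.

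Adding the bounds of Lemma 5.2(ii)–(iv) for generation $n$ gives (A1)–(A3).

Finally, let $\rho^\circ$ be the sum of the densities of the free solutions $\bar f_m$, each kept only for physical times in $[t_m,T)$. The conclusions of Lemma 5.2 hold for these densities, with $X=\bar X$. The argument above then shows that $\rho^\circ$ is admissible. $\square$

## 6 Proofs of the Main Results

### 6.1 The fixed point

Give the set of admissible densities the topology of weak-$*$ convergence in $L^\infty$ on each stage. This set is non-empty, convex, compact and metrizable.

The map $\rho\mapsto\sum\rho_m$ is continuous on it. Indeed, along a convergent sequence the fields are uniformly log-Lipschitz in $x$ on each stage, and they converge weakly in $t$ for each $x$. So every limit of characteristics is a characteristic of the limit field, and by uniqueness the flows converge locally uniformly. Hence each $f_m$ converges. The masses of the $f_m$ are fixed and summable, so the sums converge too.

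By Proposition 5.5 and the Schauder–Tychonoff theorem, there is a fixed point. For this $\rho$, the function $f=\sum f_m$ is transported by its own field, and so solves (1.1) on $[0,T)$. By Lemma 5.3, its initial datum has compact support.

### 6.2 Proof of Theorem 1.1

The main remaining point is that $f(0)$ is smooth.

During stage $n$, in frame $n$, write

$$E=E^-+E^+,\qquad E^-=\sum_{m\le n}E_m,\qquad E^+=\sum_{m>n}E_m .$$

Let $\widehat E$ be obtained from $E$ by convolving $E^-$ with a radial mollifier of radius $\ell/10$. Near the characteristics of Lemma 5.3, the field $E^-$ is harmonic, by part (iii) of that lemma. So $\widehat E=E$ there. Consequently, before time $t_m$, generation $m$ is transported by $\widehat E$. By Section 5.3 and Lemma 5.2(iii), $|E^-|\le C\lambda^{17}/\ell$. The mollified field thus has $C^k$ norm at most $C_k\lambda^{17}\ell^{-k-1}$.

**Step 1: a Lipschitz bound.** By Lemma 5.4, the log-Lipschitz constant of $E^+$ is at most $\ell^4$. Hence, over one stage and one change of frame, a distance $\delta\le1$ between two trajectories of $\widehat E$ grows to at most $e^{C\ell^{-3}}\delta^{9/10}$.

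It follows that, during stage $n$ and for $m=n+i$, $i\ge1$,

$$[\rho_m]_{C^\alpha}\le\exp(Ci\,\ell_m^{-3}),\qquad \alpha=(9/10)^i .$$

Apply (2.1), choosing $\delta$ so that $\delta^\alpha\exp(Ci\ell_m^{-3})=2^{-i}\ell_n^5$. Since $\ell_m^{-3}\le1.1^i\ell_n^{-3}$, we obtain

$$\|\nabla E_m\|_\infty\le Ci\,(1.1/1.8)^i\,\ell_n^2 .$$

Summing over $i$, we find that $E^+$ is $C^1$ in $x$, with $\|\nabla E^+\|_\infty\le C\ell^2$.

**Step 2: distortion.** Consider a characteristic as in Lemma 5.3(i). In a ball of radius $c$ about it, the field $E^--A_0x$ is harmonic, and it is $O(\lambda^{40}\ell)$ by (A2) and (A3). Hence $\nabla\widehat E=A_0+O(\lambda^{-2})$ along the characteristic.

Since $\dot Y(0)=0$, $Y(5)=0$ and $Y(0)$ is invertible, solutions of the linearized equation satisfy

$$C^{-1}\le\frac{\lambda|\delta X(5)|+|\delta V(5)|}{|\delta X(0)|+\lambda|\delta V(0)|}\le C .$$

The numerator is comparable to $|\delta X|+\lambda_{n+1}|\delta V|$ read in frame $n+1$. So a full stage in the reservoir costs only a constant factor, independent of $n$.

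From now on, constants may depend on $\lambda_0$ and on the number of derivatives. We call a quantity attached to generation $m$, or to stage $m$, *tame* if it is at most $C^{m+1}$. Since $\lambda_m$ grows logarithmically, $\exp(\lambda_m^C)$ is tame.

Let $\Phi_t$, $t\le t_m$, be the backward flow from time $t_m$, restricted to one of the convex sets $\mathcal B_q$ of stage $m-1$. At each time we use the frame of the current stage. The linearized propagator between any two times in $[0,t_m]$ is then tame. Indeed, the full stages in the reservoir cost $C^m$. Stage $m-1$ and the two incomplete stages cost $\exp(\lambda_m^C)$, by Grönwall's inequality.

**Step 3: higher derivatives.** Step 2 shows that $\nabla\Phi_t$ and its inverse are tame. It also shows that $\Phi_t(\mathcal B_q)$ contains a ball of radius $C^{-m-1}$ about each point in the support of the $q$-th bunch. The number of bunches, their derivatives at time $t_m$, and the diameters of the supports are all tame.

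Each change of frame multiplies $f$ by at most $\lambda^{-1}$. During stage $n<m$ we therefore have

$$\|f_m(t)\|_{\mathcal X}+\|\rho_m(t)\|_{\mathcal X}\le C^{m+1}\prod_{i=n}^{m-1}\lambda_i^{-1} \tag{6.1}$$

with $\mathcal X=C^1$. Because $\lambda_i$ increases to infinity, the sum of the right side over $m>n$ is at most $C'C^{n}$. By the Schauder estimates, the $C^{1,1/2}$ norm of $\widehat E$ on stage $n$ is tame.

Suppose now that the $C^{k,1/2}$ norms of $\widehat E$ are tame, for some $k\ge1$. The derivatives of $\Phi_t$ up to order $k$ solve the linearized equation, with sources that are polynomial in the lower derivatives of $\Phi_t$ and in the derivatives of $\widehat E$. The Hölder quotients of these derivatives solve equations of the same kind. By Duhamel's formula and Step 2, they are all tame. By the inverse function theorem, so is the $C^{k,1/2}$ norm of $\Phi_t^{-1}$ on the balls above.

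Thus (6.1) holds with $\mathcal X=C^{k,1/2}$. Summing over $m$ and applying the Schauder estimates, we find that the $C^{k+1,1/2}$ norms of $\widehat E$ are tame. By induction, (6.1) holds for every $k$. Taking $n=0$ and $t=0$ shows that $f(0)=\sum_mf_m(0)$ belongs to $C_c^\infty$.

**Step 4: conclusion.** On compact subintervals of $[0,T)$ the density is bounded, so the flow is Hölder continuous. Then $\rho$ is Hölder continuous, $E$ is $C^{1,\alpha}$ in $x$, and by iteration $f$ is smooth. It is therefore the classical solution with datum $f(0)$.

By (A3), in every frame $n$ the field has size at least $c$ at some point of stage $n$. Its physical size there is at least $cL_n/\tau_n^2$, which tends to infinity. Since $\rho$ is supported in the bounded set $\mathcal Z_0$, the norm $\|\rho(t)\|_\infty$ is unbounded as well. Finally, after time $t_n$, the particles of generation $n$ have physical speed at least $W_nL_n/(2\tau_n)$, which tends to infinity. Their initial speeds are bounded, so $Q_*(t)\to\infty$. $\square$

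### 6.3 Proof of Corollary 1.2

After a translation, the density of $g_0$ vanishes on $B(0,4\delta)$ for some $\delta<1/10$. We multiply $g_0$ by $\varepsilon^{-2}$ as before, and take $L_0$ small and $\tau_0=L_0^2$. Then $\mathcal Z_0\subset B(0,\delta)$ and $T\le6L_0^2$.

The generations have total mass $\mathfrak m=O(L_0^{d-4})$, which does not depend on the flow. We add to them the function transported from $(1-\varepsilon^2\mathfrak m)g_0$, so that the total mass is $\varepsilon^{-2}$.

In Definition 5.1 we now take $\rho=\rho^{\rm in}+\rho^{\rm out}$, subject to the following conditions.

- The part $\rho^{\rm in}$ is supported in $\mathcal Z_0$ and has mass at most $1$.
- The part $\rho^{\rm out}$ is supported in a fixed bounded set outside $B(0,3\delta)$. It is bounded by $\|g_0\|_\infty|B(0,P+1)|$, where $P$ bounds the speeds in $\operatorname{supp}g_0$.
- Conditions (A1)–(A3) are imposed only in $B(0,2\delta)$.

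Outside $B(0,2\delta)$ the field is bounded independently of $L_0$. So, for small $L_0$, the conditions on $\rho^{\rm out}$ are preserved by the flow.

Inside $B(0,2\delta)$, the field $E-K_d*\rho^{\rm in}$ has harmonic components and is bounded independently of $L_0$. On the torus it includes the smooth part of the periodic kernel. In frame $n$ its size is at most $C\tau_n^2/L_n$, which is less than $\ell_n^4$ for all $n$ when $L_0$ is small. We may therefore include it with the earlier generations in Proposition 5.5, and, after a cutoff, in $E^-$ in Section 6.2. The rest of the proof is unchanged, and its bounds in frame $0$ are independent of $L_0$.

In physical variables, the sum of the generations at time zero has the form

$$L_0^{d-4}F(x/L_0,L_0v),$$

where $F$ has uniformly bounded support and uniformly bounded $C^k$ norms. Its $C^{d-5}$ norm is $O(L_0)$, and its mass and kinetic energy are $O(L_0^{d-6})$. Taking $L_0$ small completes the proof. With $\Omega=\mathbb R^d$, this also gives Theorem 1.1 with unit mass for every $\varepsilon$. $\square$
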